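# Exponential mixing in total variation for stochastic PDEs forced on finitely many modes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hairer proved exponential convergence in weighted total variation for a one-dimensional reaction–diffusion equation in which all but finitely many Fourier modes are forced. We obtain the same conclusion when only finitely many modes are forced, in every dimension. The forced modes must satisfy a Hörmander condition, which is necessary for odd nonlinearities. The main step is to show that these equations are strong Feller at every positive time. The same proof gives the strong Feller property and total variation mixing for the two-dimensional Navier–Stokes equations with the degenerate forcing of Hairer and Mattingly.

## 1. Results

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ and $H=H^s(\mathbb T^d)$ with $s>d/2$. Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $H$. Let $(e_k)_{k\in\mathbb Z^d}$ be the real trigonometric orthonormal basis of $H$, so that $e_k,e_{-k}$ span $\cos k\cdot\xi$ and $\sin k\cdot\xi$. Consider

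$$du=(\Delta u-P(u))\,dt+dW,\qquad W=\sum_k q_kW_ke_k. \tag{RD}$$

The $W_k$ are independent Brownian motions, $q_k\ge0$, and $\sum q_k^2<\infty$. The polynomial $P$ has odd degree $m+1\ge3$ and positive leading coefficient. Let $\mathcal P_t$ be the Markov semigroup, and put
$$\mathcal K=\{k:q_kq_{-k}>0\}.$$
The norm $\|\cdot\|_{TV}$ is the total mass of the variation of a measure.

### Previous results

Hairer [H], building on Eckmann–Hairer [EH], treated $d=s=1$ under the assumption
$$c|k|^{-2\alpha}\le q_k\le C|k|^{-2\beta}\quad(|k|>k_*),\qquad \alpha\ge2,\quad \alpha-\tfrac18<\beta\le\alpha. \tag{1}$$
He proved exponential convergence in weighted total variation, uniformly in the initial law.

For finitely many forced modes, the strongest general theory is that of Hairer and Mattingly [HM06, HM08, HM11]. It gives the *asymptotic* strong Feller property, unique ergodicity and convergence in Wasserstein distances. Reaction–diffusion equations are treated in [HM11, §8.4]. Densities for finite-dimensional projections were obtained in [MP, BM].

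Later mixing results for bounded degenerate noise [KNS] and for localized white noise [LXZ] also concern Lipschitz or $C^1$ observables. For *linear* equations, the strong Feller property is equivalent to null controllability [DZ], and it can hold with rank-one noise [LX].

To my knowledge, neither the strong Feller property nor total variation mixing was known for (RD) or for Navier–Stokes with finitely many forced modes.

### New results

We assume one of the following.

* **(A)** The set $\mathcal K-\mathcal K$ generates the group $\mathbb Z^d$, and $q_k\le C\exp(-(\log|k|)^\rho)$ for some $\rho>2$ and all $k\ne0$.
* **(B)** For some $\sigma\in(0,2)$, we have $q_k\ge\exp(-|k|^\sigma)$ for all large $|k|$.

**Theorem 1.** *Assume (A) or (B).*

*(a) For all $t,R,A>0$ there is $C$ such that*
$$\|\mathcal P_t(x,\cdot)-\mathcal P_t(y,\cdot)\|_{TV}\le C\,\bigl|\log\|x-y\|\bigr|^{-A}$$
*whenever $\|x\|\le R$ and $0<\|x-y\|\le\frac12$. In particular, $\mathcal P_t$ is strong Feller.*

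*(b) There is a unique invariant probability measure $\mu_*$. Every $\mathcal P_t(x,\cdot)$ with $t>0$ is equivalent to $\mu_*$.*

*(c) There is $\lambda_*>0$ with the following property. Let $p\ge1$ and $t_*>0$, and let $\gamma\ge0$ satisfy*
$$\sum_kq_k^2(1+|k|)^{2(\gamma-s-1)}<\infty. \tag{2}$$
*Then there is $C$ such that, for every probability measure $\mu$ on $H$ and every $t\ge t_*$,*
$$\int(1+\|u\|_{H^\gamma}^p)\,|\mathcal P_t^*\mu-\mu_*|(du)\le Ce^{-\lambda_*t}.$$

The decay condition in (A) holds for every noise acting on finitely many modes. For $d=1$ it suffices to force $1,\cos\xi,\sin\xi$. It also suffices to force the four modes with frequencies $n$ and $n+1$, however large $n$ is.

Case (B) contains the theorem of [H], after rescaling space and time. Indeed, (1) implies (B), and it implies (2) for $\gamma\le1+2\alpha$. No matching upper and lower bounds on $q_k$ are needed.

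The algebraic condition in (A) is sharp.

**Theorem 2.** *Suppose that $P$ is an odd function, that $q_k=0$ for $k\notin\mathcal K$, and that $\mathcal K-\mathcal K$ does not generate $\mathbb Z^d$. Then, for $x$ in a dense open set, $\mathcal P_t(x,\cdot)$ and $\mathcal P_t(0,\cdot)$ are mutually singular for every $t$.*

Now consider the vorticity equation on the mean-zero space $L^2_0(\mathbb T^2)$:
$$du=\bigl(\nu\Delta u-\operatorname{div}(u\,\nabla^\perp\Delta^{-1}u)\bigr)dt+dW. \tag{NS}$$
We make the assumption of [HM06]: the set $\mathcal K\subset\mathbb Z^2\setminus\{0\}$ is finite, generates $\mathbb Z^2$ and contains two vectors of different lengths, and $q_k=0$ outside $\mathcal K$. An example is $\mathcal K=\{\pm(1,0),\pm(1,1)\}$.

**Theorem 3.** *For (NS), with any $\nu>0$ and $t>0$, the map $x\mapsto\mathcal P_t(x,\cdot)$ is continuous in total variation on $L_0^2$. The invariant measure satisfies, for some $C,\lambda_*>0$,*
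$$\|\mathcal P_t(x,\cdot)-\mu_*\|_{TV}\le C(1+\|x\|_{L^2}^2)e^{-\lambda_*t}.$$

### Method

We show that the linearized equation can be approximately controlled on the frequencies $|k|\le N$, in time $O(N^{-2})$, at cost $\exp(N^\theta)$ with $\theta<2$. An iteration in the style of Lebeau–Robbiano [LR] then couples nearby solutions in finite time.

Reaching frequency $N$ takes of order $N$ Lie brackets. Arguments based on Norris' lemma lose a power at each bracket, which is far too expensive here. Instead, we identify an entire bracket as one Taylor coefficient and apply a Remez inequality. The Markov property and a net argument make the resulting bound uniform over directions.

We also use the inverse Jacobian from Malliavin's proof of Hörmander's theorem, Fourier weights as in Foias–Temam [FT], and non-adapted shifts of the noise, as in [HM06, KNS].

## 2. Preliminaries

We treat both equations as
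$$du=(\Delta u+F(u))\,dt+dW,$$
where $F$ is a polynomial map of degree $m+1$ with top homogeneous part $F_*$. For (NS) we have $m=1$. In that case we rescale to $\nu=1$, omit the index $k=0$, and take $H$ to be the mean-zero subspace of $H^2$, where the equation is globally well posed [KS, Ch. 2].

Let $\Pi_N$ project onto $|k|\le N$. Fix $R\ge1$. Constants may depend on the equation, on $R$ and on fixed exponents. They never depend on $N$ or on the initial condition $x$ with $\|x\|\le R$. An event holds *with overwhelming probability* (w.o.p.) if its probability is at least $1-C_AN^{-A}$ for every $A$. Inner products are extended bilinearly to complex vectors.

A *weight* is a bounded even function $w:\mathbb Z^d\to[1,\infty)$ with $w(0)=1$ and $w(k+l)\le w(k)w(l)$. Put $\|u\|_w^2=\sum w(k)^2\langle u,e_k\rangle^2$. Applying the algebra property of $H^s$ to the functions with Fourier coefficients $w|\hat u|$ and $w|\hat v|$ gives
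$$\|uv\|_w\le C\|u\|_w\|v\|_w,$$
uniformly in $w$. Thus the multilinear parts of $(1-\Delta)^{-1/2}F$ are bounded uniformly in $w$.

Let $Z_t=\int_0^te^{(t-t')\Delta}dW_{t'}$. A computation in each mode gives
$$\mathbb E\|Z_t-Z_{t'}\|_w^2\le2|t-t'|\sum q_k^2w(k)^2.$$
By Gaussian moment bounds and Kolmogorov's criterion, for $T\le1$ and every $A$,
$$\mathbb P\bigl(\|Z_t-Z_{t'}\|_w\le|t-t'|^{3/8}\text{ for all }t,t'\le T\bigr)\ge1-C_AT^A. \tag{3}$$
Here $C_A$ depends on $w$ only through an upper bound for $\sum q_k^2w(k)^2$.

The mild equation is
$$u_t=e^{t\Delta}x+Z_t+\int_0^te^{(t-t')\Delta}F(u_{t'})\,dt'.$$
Let $J_{t,t'}$ be the propagator, from time $t$ to time $t'$, of $\dot v=\Delta v+DF(u)v$. We have $\|e^{t\Delta}(1-\Delta)^{1/2}\|\le Ct^{-1/2}$ for $t\le1$, so the contraction principle gives the following.

**Local bounds.** If $T$ is small in terms of $R$, $\|x\|\le R+1$ and $\sup_{t\le T}\|Z_t\|\le3$, then for $t\le t'\le T$
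$$\|u_t-e^{t\Delta}x-Z_t\|\le1,\qquad \|J_{t,t'}-e^{(t'-t)\Delta}\|\le C\sqrt{t'-t}. \tag{4}$$
On the same set, the first two derivatives of $(x,Z)\mapsto u_T$ are bounded by $C$. These statements also hold, uniformly, in weighted norms and for Galerkin truncations.

**Lemma 4.** *For (RD), the solution exists globally and depends continuously on $(x,Z)\in H\times C([0,T];H)$. Under (2), $\sup_{x\in H}\mathbb E\|u_t\|_{H^\gamma}^p<\infty$ for all $t>0$ and $p\ge1$.*

*Proof.* The function $v=u-Z$ solves $\dot v=\Delta v-P(v+Z)$. Let $M=1+\sup_{t\le T}\|Z_t\|_\infty$. Where $|v|\ge CM$, we have $\operatorname{sgn}(v)P(v+Z)\ge c|v|^{m+1}$. Comparison with spatially constant functions gives
$$\|u_t\|_\infty\le CM+\min(\|x\|_\infty,Ct^{-1/m}). \tag{5}$$
For $a\ge0$, Moser's product estimate gives
$$\|P(u)\|_{H^a}\le C(1+\|u\|_\infty)^m(1+\|u\|_{H^a}).$$
With $a=s$, this estimate, (5) and Gronwall's lemma exclude blow-up. Continuous dependence then follows from the local theory.

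By (2), all moments of $\|Z_t\|_{H^\gamma}$ are bounded on $[0,T]$. Suppose that all moments of $\|u_t\|_{H^a}$ are bounded on $[t_1,T]$, uniformly in $x$. The mild equation started at $t_1$, together with (5) and Moser's estimate, gives the same for $H^{\min(a+1,\gamma)}$ on $[2t_1,T]$. Start from $a=0$, using (5), and iterate. ∎

From now on $N$ is a large real number, $\|x\|\le R$, and
$$\tau=4N^{-2},\qquad \mathcal O(\phi)=\max_{|k|\le N}\ \sup_{t\le\tau}\ q_k|\langle\phi,J_{t,\tau}e_k\rangle|.$$
The central estimate is the following.

**Proposition 5.** *In each of the cases (A), (B) and (NS), there is $\theta\in(0,2)$ such that, w.o.p.,*
$$\|\Pi_N\phi\|\le\tfrac1{25}\|\phi\|+e^{N^\theta}\mathcal O(\phi)\qquad\text{for all }\phi\in H. \tag{6}$$

It is proved in Sections 3–5.

## 3. Two algebraic lemmas

The first lemma is a crude form of the Remez inequality.

**Lemma 6.** *There is an absolute constant $C$ such that the following hold for every polynomial $p$ of total degree at most $n$.*

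*(i) If $p$ has two variables and $S\subset[0,1]^2$ has area at least $1/2$, then every coefficient of $p$ has modulus at most $C^n\sup_S|p|$.*

*(ii) In any number of variables, $\sup_{z_i\in\mathbb C,\,|z_i|\le1}|p|\le C^n\sup_{z_i\in[1,2]}|p|$.*

*Proof.* Assume $n\ge1$. A subset of $[0,1]$ of length at least $1/4$ contains $n+1$ points separated by $1/(10n)$. By Lagrange interpolation, the coefficients of a one-variable polynomial are bounded by its supremum on that set times
$$\sum_{j=0}^n\frac{2^n(10n)^n}{j!(n-j)!}\le(40e)^n.$$
In (i), the first coordinates whose fibres in $S$ have length at least $1/4$ form a set of length at least $1/4$. Apply the one-variable bound twice.

For (ii), let $c=(\frac32,\dots,\frac32)$. Apply (i) with $S=[0,1]^2$ to
$$(t,t')\mapsto p\bigl(c+\tfrac t{10}\operatorname{Re}(z-c)+\tfrac{t'}{10}\operatorname{Im}z\bigr),$$
and evaluate at $(10,10i)$. ∎

For (RD), fix a finite symmetric $\mathcal K_0\subset\mathcal K$ such that $\mathcal K_0-\mathcal K_0$ generates $\mathbb Z^d$. Such a set exists under both (A) and (B). For (NS), put $\mathcal K_0=\mathcal K$. Let $G=\operatorname{span}\{e_l:l\in\mathcal K_0\}$, with complexification $G_{\mathbb C}$.

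**Lemma 7.** *For every $N\ge1$ and $\psi\in H$ there are an integer $0\le a\le CN$, an index $l\in\mathcal K_0$, and $f_1,\dots,f_a\in G_{\mathbb C}$ of norm at most one, such that*
$$|\langle\psi,DF_*(f_1)\cdots DF_*(f_a)e_l\rangle|\ge C^{-N}\|\Pi_N\psi\|.$$

*Proof.* Put $\chi_k=e^{ik\cdot\xi}$. Some $|k|\le N$ satisfies $|\langle\psi,\chi_k\rangle|\ge cN^{-d/2}\|\Pi_N\psi\|$. It therefore suffices to write $\chi_k$ as a combination of vectors of the stated form, with coefficients whose moduli sum to at most $C^N$.

*Equation (RD).* Here $DF_*(f)$ is a nonzero constant times multiplication by $f^m$. Fix $l\in\mathcal K_0$. The symmetric set $\mathcal K_0+\mathcal K_0$ generates $\mathbb Z^d$, so $k-l$ is a sum of an even number, at most $CN$, of elements of $\mathcal K_0$. Since $m$ is even, adding pairs $l,-l$ makes this number a multiple $am$ of $m$.

By polarization, each product $\chi_{k_1}\cdots\chi_{k_m}$ with $k_i\in\mathcal K_0$ is a combination, with bounded coefficients, of $2^m$ powers $f^m$ with $f\in G_{\mathbb C}$ and $\|f\|\le1$. Multiply $a$ such identities.

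*Equation (NS).* Here
$$DF_*(\chi_j)\chi_k=\pm(j^\perp\cdot k)(|j|^{-2}-|k|^{-2})\chi_{k+j}.$$
Call a step $k\to k+j$ with $j\in\mathcal K$ *admissible* if this coefficient is nonzero. Its modulus is then bounded below by a positive constant. By [HM06, §4], every nonzero $k$ can be reached from $\mathcal K$ by admissible steps. We must check that $C|k|$ steps suffice.

The set $\mathcal K$ is symmetric and spans $\mathbb R^2$. So for large $|k|$ there is $j\in\mathcal K$ with $|k-j|\le|k|-c$. If $j$ is not parallel to $k$, the step $k-j\to k$ is admissible. Otherwise choose $j'\in\mathcal K$ not parallel to $j$, and use the admissible steps
$$k-j\to k-j+j'\to k+j'\to k.$$
Induction on $|k|$ gives the bound. ∎

## 4. Proof of Proposition 5 for (A) and (NS)

For (NS), take $\rho=3$. Fix $\eta$ with $1/(\rho-1)<\eta<1$, and set
$$L=\lceil e^{N^\eta}\rceil,\qquad r=L^{-d-4},\qquad E=\Pi_LH,\qquad b(y)=\Delta y+\Pi_LF(y).$$
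Consider the Galerkin equation on $E$ and its inverse Jacobian:
$$dy=b(y)\,dt+\Pi_L\,dW,\qquad \dot K=-K\,Db(y). \tag{7}$$
Solutions do not explode, because $\langle y,b(y)\rangle_{L^2}\le C$. On the complex ball $\|y\|\le R+5$,
$$\|b(y)\|+\|Db(y)\|\le CL^2. \tag{8}$$

### 4.1. One fixed direction

**Lemma 8.** *There is $C_0$ such that the following holds for large $N$, with $\epsilon_0=L^{-C_0N}$. Let $y_0,\psi\in E$ be deterministic, with $\|y_0\|\le R+3$, $\|\psi\|\le3$ and $\|\Pi_N\psi\|\ge1/100$. Then the solution of (7) started at $(y_0,\mathrm{Id})$ satisfies*
$$\mathbb P\Bigl(\max_{l\in\mathcal K_0}\sup_{t\le r}|\langle\psi,K_te_l\rangle|\ge\epsilon_0\Bigr)\ge\frac1{20}.$$

*Proof.* Take $a,l,f_j$ from Lemma 7, and put $b_*=\Pi_LF_*$. All the frequencies involved are at most $CN\le L$, so
$$|\langle\psi,Db_*(f_1)\cdots Db_*(f_a)e_l\rangle|\ge C^{-N}. \tag{9}$$
If $a=0$, take $t=0$. Assume now that $a\ge1$.

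**Step 1: a Taylor expansion.** For a continuous path $h:[0,1]\to E_{\mathbb C}$ and $\mu\in\mathbb C$, consider
$$Y(t)=y_0+h(t)+\mu\int_0^tb(Y),\qquad K(t)=\mathrm{Id}-\mu\int_0^tK\,Db(Y). \tag{10}$$
Put $\Phi(\mu,h)=\langle\psi,K(1)e_l\rangle$. By (8) and Picard iteration, $\Phi$ is holomorphic and $|\Phi|\le6$ for $|\mu|\le L^{-3}$ and $\sup\|h\|\le1$. Write
$$\Phi(\mu,h)=\sum_j\mu^j\Phi_j(h).$$

Induction in (10) shows that the coefficients of $\mu^j$ in $Y$ and $K$ are polynomials in $h$, of degrees at most $mj+1$ and $mj$ respectively. It also shows that their homogeneous parts of these degrees are the coefficients for the *top system*, which is (10) with $y_0=0$ and $b$ replaced by $b_*$. Let $\Phi_a^*$ be the homogeneous part of $\Phi_a$ of degree $ma$.

**Step 2: a path on which $\Phi_a^*$ is not too small.** We claim that there is a real path $h$, of norm one in the Cameron–Martin space of $\Pi_LW$ on $[0,1]$, such that
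$$|\Phi_a^*(h)|\ge N^{-CN}. \tag{11}$$

Take $g_1,\dots,g_a\in G$, put $g_0=0$, and take durations $\delta_1,\dots,\delta_{2a}>0$. Consider the path which, for $j=1,\dots,a$, moves linearly from $g_{j-1}$ to $g_j$ in time $\delta_{2j-1}$ and then rests at $g_j$ for time $\delta_{2j}$. Drive the top system with this path. Let $p(\delta,g)$ be the coefficient of $\mu^a$ in the final value of $\langle\psi,Ke_l\rangle$.

Parametrize the $i$th piece by $[0,1]$ and put $X=Y-h$. On this piece,
$$X'=\mu\delta_i\,b_*(X+h),\qquad K'=-\mu\delta_i\,K\,Db_*(X+h).$$
Hence $p$ is a polynomial of degree at most $(m+1)a$ in $\delta$ and the coordinates of the $g_j$. We may therefore substitute complex values.

Set $g_j=\zeta_jf_j$. We compute the coefficient of $\prod_{j=1}^a\delta_{2j}\zeta_j^m$ in $p$. For this purpose we may set the odd-numbered durations to zero and work modulo all $\delta_{2j}^2$ and all $\zeta_j^{m+1}$. The values after the $j$th rest then satisfy
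$$X_j\equiv X_{j-1}+\mu\delta_{2j}b_*(X_{j-1}+\zeta_jf_j),$$
$$K_j\equiv K_{j-1}\bigl(\mathrm{Id}-\mu\delta_{2j}Db_*(X_{j-1}+\zeta_jf_j)\bigr).$$
Since $X_0=0$ and $b_*$ is homogeneous of degree $m+1$, we get $X_j\equiv0$ for all $j$. The required coefficient is therefore
$$(-1)^a\langle\psi,Db_*(f_1)\cdots Db_*(f_a)e_l\rangle.$$

By (9) and Cauchy's inequality, $|p|\ge C^{-N}$ somewhere on the unit polydisc. By Lemma 6(ii), the same holds, with a larger $C$, at a point whose coordinates all lie in $[1,2]$.

The corresponding real path has duration $T\le4a$. Its reparametrization $\tilde h$ on $[0,1]$ satisfies $\Phi_a^*(\tilde h)=T^{-a}p(\delta,g)$. It takes values in the fixed space $G$ and has Cameron–Martin norm at most $Ca$. Normalizing $\tilde h$ loses at most a factor $(Ca)^{ma}$. This proves (11).

**Step 3: anti-concentration.** On $[0,1]$ write $\Pi_LW=B+zh$, where $z$ is a standard normal variable independent of the path $B$. We have $\sup\|h\|\le C$. With probability at least $1/2$, we also have $\sup\|B\|\le C$. Fix such a path $B$, and define
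$$\Psi(\lambda,z)=\Phi\bigl(r\lambda^2,\sqrt r\,\lambda(B+zh)\bigr)=\sum_n\lambda^n\Psi_n(z).$$
This function is holomorphic and bounded by $6$ for $|\lambda|\le L$ and $|z|\le1$. Thus $|\Psi_n(z)|\le6L^{-n}$ for $|z|\le1$.

The homogeneous part of $\Phi_j$ of degree $i\le mj$ contributes $\lambda^{2j+i}$ times a polynomial in $z$ of degree at most $i$. In particular, $\Psi_n$ is a polynomial of degree at most $n$. A contribution to the monomial $\lambda^{(m+2)a}z^{ma}$ requires
$$2j+i=(m+2)a,\qquad ma\le i\le mj.$$
These conditions force $j=a$ and $i=ma$. So, **whatever $B$ is**, the coefficient of this monomial equals
$$r^{(m+2)a/2}\,\Phi_a^*(h).$$
By (11), its modulus is at least $L^{-C_1N}$. We choose $C_1$ so that also $C_1N\ge(m+2)a$.

Truncate the series in $\lambda$ at $n=\lceil2C_1N\rceil$. On $[0,1]^2$ the error is at most $L^{-2C_1N}$. By Lemma 6(i), the truncated polynomial has modulus at least $C^{-N}L^{-C_1N}$ on a subset of $[0,1]^2$ of area at least $1/2$. For large $N$, it follows that $|\Psi|\ge L^{-2C_1N}$ on this subset. Put $C_0=2C_1$.

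By Brownian scaling, $K_{r\lambda^2}$ has the law of $K(1)$ in (10) with parameters $(r\lambda^2,\sqrt r\lambda\,\Pi_LW)$. The standard normal density exceeds $1/5$ on $[0,1]$. Hence
$$\int_0^1\mathbb P\bigl(|\langle\psi,K_{r\lambda^2}e_l\rangle|\ge\epsilon_0\bigr)\,d\lambda\ge\tfrac12\cdot\tfrac12\cdot\tfrac15,$$
which proves the lemma. ∎

### 4.2. The Galerkin error

Put
$$\kappa=\tfrac12(\log L)^\rho,\qquad w(k)=\exp\bigl(\kappa\min(|k|/L,1)\bigr).$$
We have $\kappa\ge N^{\eta\rho}/2$, $\log(1/\epsilon_0)\le CN^{1+\eta}$ and $\eta\rho>1+\eta$. Therefore
$$e^{-\kappa}=o(\epsilon_0). \tag{12}$$

The function $(\log t)^\rho/t$ is eventually decreasing. It follows that $\log w(k)\le C+\frac12(\log|k|)^\rho$ for $k\neq0$, so $\sum q_k^2w(k)^2\le C$. By (3), the event
$$\Omega_1=\Bigl\{\sup_{t\le\tau}\|Z_t\|_w\le1\Bigr\}$$
holds w.o.p.

Define the weights $w_t=w^{\min(2t/\tau,1)}$. For large $N$ we have $4\kappa\le\tau L$, which gives
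$$\|e^{(t-t')\Delta}v\|_{w_t}\le\|e^{(t-t')\Delta/2}v\|_{w_{t'}}\qquad(t'\le t).$$
The contraction argument for (4) thus works in the norm $\sup_t\|u_t\|_{w_t}$, where $w_0=1$. On $\Omega_1$ it gives $\|u_t\|_w\le R+2$ for $t\in[\tau/2,\tau]$. The linearized equation then gives $\|J_{t,t'}e_l\|_w\le C$ on that interval, for $l\in\mathcal K_0$. Consequently
$$\|(1-\Pi_L)u_t\|+\|(1-\Pi_L)J_{t,t'}e_l\|\le Ce^{-\kappa}. \tag{13}$$

Let $t_0=\tau-L^{-3}\ge\tau/2$. Start (7) at time $t_0$ from $(\Pi_Lu_{t_0},\mathrm{Id})$. Its linearized propagator is $\bar J_{t,t'}=K_{t'}^{-1}K_t$. On $\Omega_1$, the local bounds and (8) give
$$\|y_t\|\le R+3,\qquad\|K_t^{\pm1}-\mathrm{Id}\|\le C/L\le1/200\qquad(t_0\le t\le\tau). \tag{14}$$

Subtracting the mild equations and using (13), we obtain, with suprema over $[t_0,\tau]$,
$$\sup\|u-y\|\le Ce^{-\kappa}+C\sqrt\tau\sup\|u-y\|.$$
Hence $\sup\|u-y\|\le Ce^{-\kappa}$. The same subtraction for the linearized equations gives, on $\Omega_1$,
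$$\|(J_{t,\tau}-\bar J_{t,\tau})e_l\|\le Ce^{-\kappa}\qquad(t_0\le t\le\tau,\ l\in\mathcal K_0). \tag{15}$$

### 4.3. All directions at once

Let
$$\Sigma=\{\psi\in E:\|\psi\|\le2,\ \|\Pi_N\psi\|\ge1/50\}.$$
Choose a deterministic $\epsilon_0/4$-net in $\Sigma$ with at most $(C/\epsilon_0)^{\dim E}\le\exp(CL^dN\log L)$ points. Put $t_j=t_0+jr$ for $0\le j\le M=L^{d+1}$, so that $t_M=\tau$.

Fix a net point $\psi$. Let $D_j$ be the event that, for all $t\in[t_0,t_j]$,
$$\|y_t\|\le R+3,\qquad\|K_t-\mathrm{Id}\|\le1/200,\qquad\max_{l\in\mathcal K_0}|\langle\psi,K_te_l\rangle|<\epsilon_0.$$
This event is determined by the noise up to time $t_j$. On it, the pair $(y_{t_j},K_{t_j}^*\psi)$ satisfies the hypotheses of Lemma 8. Moreover, $K_{t_j}^{-1}K_t$ is the inverse Jacobian of (7) restarted at $t_j$. The Markov property gives
$$\mathbb P(D_{j+1})\le\tfrac{19}{20}\mathbb P(D_j).$$
The probability that $D_M$ occurs for some net point is therefore at most
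$$\exp(CL^dN\log L)\,(19/20)^{L^{d+1}}\le e^{-L}$$
for large $N$. Work on $\Omega_1$ and outside this exceptional event.

Let $\|\phi\|=1$. If $\|\Pi_N\phi\|\le1/25$, then (6) is trivial. Otherwise, (14) shows that $\psi=(K_\tau^{-1})^*\Pi_L\phi$ lies in $\Sigma$. Comparing $\psi$ with a net point, we find $t\in[t_0,\tau]$ and $l\in\mathcal K_0$ such that
$$|\langle\phi,\bar J_{t,\tau}e_l\rangle|=|\langle\psi,K_te_l\rangle|\ge\epsilon_0/2.$$
By (12) and (15), $\mathcal O(\phi)\ge c\epsilon_0\ge\exp(-CN^{1+\eta})$. This proves (6) for any $\theta\in(1+\eta,2)$. ∎

## 5. Proof of Proposition 5 for (B)

Here only finitely many modes need to be recovered through brackets. We use quadratic variations of non-adapted processes, in the spirit of [MP, BM, HM11].

Let $I=[\tau/4,\tau/2]$. Pathwise estimates in this section are made on the event in (3) with $w=1$ and $T=\tau$, which holds w.o.p. On it, $u-Z$ and $t\mapsto J_{t,\tau}$ (in operator norm) are $3/4$-Hölder on $I$, with constant $CN^2$. To see this, use $\|e^{(t+\delta)\Delta}-e^{t\Delta}\|\le(\delta/t)^{3/4}$ in the mild equation and in the identity
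$$J_{t,\tau}=e^{(\tau-t)\Delta}-\int_t^\tau J_{t',\tau}P'(u_{t'})e^{(t'-t)\Delta}\,dt'.$$

Call a family of random vectors $(Y_t)_{t\in I}$ *observed* if for every $A$ there is $A'$ with the following property. For large $N$, for every $\|x\|\le R$ and every $t\in I$, with probability at least $1-N^{-A}$,
$$|\langle\phi,Y_t\rangle|\le N^{-A}\|\phi\|+N^{A'}\mathcal O(\phi)\qquad\text{for all }\phi.$$
For a fixed polynomial $p$ and a fixed trigonometric polynomial $g$, put
$$Y_t^{p,g}=J_{t,\tau}(p(u_t)g).$$

**Claim 1.** *For fixed $k\in\mathcal K$, the family $Y^{P',e_k}$ is observed.*

We have $\partial_tJ_{t,\tau}e_k=|k|^2J_{t,\tau}e_k+Y_t^{P',e_k}$. The right side is $3/8$-Hölder on $I$ with constant $N^C$. A difference quotient with step $\delta$ therefore gives
$$|\langle\phi,Y_t^{P',e_k}\rangle|\le N^C\delta^{3/8}\|\phi\|+C\delta^{-1}\mathcal O(\phi).$$
Take $\delta$ to be a large negative power of $N$.

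**Claim 2.** *If $Y=Y^{p,g}$ is observed and $l\in\mathcal K$ is fixed, then $Y^{p',e_lg}$ is observed.*

Fix $t\in I$ and an integer $n\ge N$, and put $\delta=n^{-8}$. Let $t_j=t\pm j\delta$ for $0\le j\le n$, with the sign chosen so that these points lie in $I$. Write $[X]_j=X_{t_{j+1}}-X_{t_j}$, and define the bounded operator $\mathcal Bv=J_{t,\tau}(p'(u_t)gv)$. Taylor's formula and the Hölder bounds give
$$[Y]_j=\mathcal B[Z]_j+O\bigl(N^C(n\delta)^{3/4}\bigr).$$

Put $\Xi=(n\delta)^{-1}\sum_{j<n}[Z]_j[W_l]_j$. We check that
$$\mathbb E\|\Xi-q_le_l\|^2\le C/n.$$
The part of $Z$ orthogonal to $e_l$ is independent of $W_l$, and its increments have second moment at most $C\delta$. It therefore contributes at most $C/n$. For the remaining part, $\langle[Z]_j,e_l\rangle=q_l[W_l]_j+O_{L^4}(\delta)$, and $(n\delta)^{-1}\sum[W_l]_j^2$ has mean $1$ and variance $2/n$.

Outside an event of probability $Cn^{-1/2}$, we thus have
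$$\|\Xi-q_le_l\|\le n^{-1/4},\qquad (n\delta)^{-1}\sum|[W_l]_j|\le2\delta^{-1/2}=2n^4.$$
Since $(n\delta)^{3/4}n^4=n^{-5/4}$, it follows that
$$\Bigl\|q_lY_t^{p',e_lg}-\frac1{n\delta}\sum_{j<n}[Y]_j[W_l]_j\Bigr\|\le N^Cn^{-1/4}.$$
The normalized sum is a combination of the $Y_{t_j}$ with coefficients of total modulus at most $4n^4$. Given $A$, first take $n$ of the order of a sufficiently large power of $N$. Then apply the hypothesis on $Y$ at the $n+1$ times $t_j$, with a sufficiently large exponent. This proves Claim 2.

The derivative $P^{(m+1)}$ is a nonzero constant. By Claim 1 and $m$ applications of Claim 2, $J_{t,\tau}(e_{k_0}\cdots e_{k_m})$ is observed for all fixed $k_i\in\mathcal K$. Since $\mathcal K$ is cofinite, every $k$ can be written as $k_0+mk_1$ with $k_0,k_1\in\mathcal K$. So $J_{t,\tau}e_k$ is observed for every fixed $k$.

By (4), $\|J_{t,\tau}e_k-e_k\|\le C_k/N$. Fix $A$, and consider the finitely many $k$ for which the bound in (B) fails. With probability at least $1-CN^{-A}$, they all satisfy
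$$|\langle\phi,e_k\rangle|\le CN^{-1}\|\phi\|+N^{A'}\mathcal O(\phi)\qquad\text{for all }\phi.$$
For the other $|k|\le N$, taking $t=\tau$ gives $|\langle\phi,e_k\rangle|\le e^{N^\sigma}\mathcal O(\phi)$. Summing proves (6) for any $\theta\in(\sigma,2)$. ∎

## 6. Continuity in total variation

This section applies to all three cases. For a continuous function $\varphi:H\to[0,1]$, define the upper semicontinuous function
$$\varphi^{[\varepsilon]}(x)=\inf_{\|y-x\|\le\varepsilon}\varphi(y).$$
The next lemma says that a sufficiently small distance can be halved in time $\tau$, with small probability of failure.

**Lemma 9.** *Fix $A$. For large $N$, put $\Theta=e^{N^\theta}$ and $\varepsilon=\Theta^{-20}$. Then, for every continuous $\varphi:H\to[0,1]$ and every $\|x\|\le R$,*
$$(\mathcal P_\tau\varphi)^{[\varepsilon]}(x)\ge\mathcal P_\tau\bigl(\varphi^{[\varepsilon/2]}\bigr)(x)-N^{-A}.$$

*Proof.* Fix $y$ with $\|y-x\|\le\varepsilon$.

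**Step 1: finitely many noise coordinates.** Divide $[0,\tau]$ into $\lceil\Theta^4\rceil$ equal intervals $I$. The variables
$$z_{k,I}=|I|^{-1/2}\int_IdW_k,\qquad|k|\le N,$$
form a standard Gaussian vector $z\in\mathbb R^n$ with $n\le\Theta^5$. We have $Z=Z'+\mathcal Lz$, where $Z'$ is independent of $z$ and $\mathcal L$ is a deterministic linear map. By Cauchy–Schwarz,
$$\sup_{t\le\tau}\|(\mathcal Lz)_t\|\le C\sqrt\tau\,|z|\le|z|.$$

Condition on $Z'$, and write $u_\tau=S(x,z)$. Then $D_xS=J_{0,\tau}$, and the columns of $\mathcal A=D_zS$ are
$$|I|^{-1/2}\int_Iq_kJ_{t,\tau}e_k\,dt.$$
Call $z$ *good* if $\sup_{t\le\tau}\|Z_t\|\le1$ and (6) holds for the solution started at $x$. Unconditionally, $z$ is good w.o.p.

**Step 2: a control at a good point.** For $t\le t'$ in the same interval $I$ and $|k|\le N$, (4) gives
$$\|(J_{t,\tau}-J_{t',\tau})e_k\|\le C\|J_{t,t'}e_k-e_k\|\le CN|I|^{1/2}\le C\Theta^{-2}.$$
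Hence $\mathcal O(\phi)\le N\Theta^2|\mathcal A^*\phi|+C\Theta^{-2}\|\phi\|$. Also by (4),
$$\|J_{0,\tau}^*\phi\|\le\|\Pi_N\phi\|+(e^{-4}+C/N)\|\phi\|.$$
Together with (6), these bounds give, for large $N$,
$$\|J_{0,\tau}^*\phi\|\le\tfrac14\|\phi\|+\Theta^4|\mathcal A^*\phi|.$$

Multiplied by $\varepsilon$, the right side is the support function of the closed convex symmetric set
$$\{\mathcal Av+\zeta:\ |v|\le\Theta^4\varepsilon,\ \|\zeta\|\le\varepsilon/4\}.$$
By the separation theorem, this set contains $J_{0,\tau}(y-x)$. Thus there is $v\in\mathbb R^n$ with
$$|v|\le\Theta^4\varepsilon=\Theta^{-16},\qquad\|J_{0,\tau}(y-x)+\mathcal Av\|\le\varepsilon/4. \tag{16}$$

**Step 3: a piecewise constant shift.** Partition $\mathbb R^n$ into a grid of cubes of side $\Theta^{-8}$. Their diameter is at most $\Theta^{-5}$. In each cube $U$ containing a good point, choose one such point and a vector $v_U$ satisfying (16) there. The second derivatives of $S$ are bounded by $C$ within distance one of the chosen point. So for all $z\in U$,
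$$\|S(y,z+v_U)-S(x,z)\|\le\varepsilon/4+C\Theta^{-5}\Theta^4\varepsilon\le\varepsilon/2.$$

Let $U^-$ consist of the points of $U$ at distance greater than $\Theta^{-16}$ from its boundary. The sets $U^-+v_U\subset U$ are disjoint. The union of all the strips $U\setminus U^-$ has Gaussian measure at most $Cn\Theta^{-8}\le C\Theta^{-3}$.

The standard Gaussian density $\mathsf g$ satisfies $\mathsf g(z+v)\ge(1-|z||v|-|v|^2)\mathsf g(z)$. Summing over the cubes that contain good points, we obtain
$$\begin{aligned}
\int\varphi(S(y,z))\,\mathsf g(z)\,dz
&\ge\sum_U\int_{U^-}\varphi^{[\varepsilon/2]}(S(x,z))\,\mathsf g(z+v_U)\,dz\\
&\ge\int\varphi^{[\varepsilon/2]}(S(x,z))\,\mathsf g(z)\,dz-\mathbb P(z\text{ is not good}\mid Z')-C\Theta^{-3}.
\end{aligned}$$
The first and last expressions do not involve the choices of $v_U$, so no measurable selection is needed. Averaging over $Z'$ and taking the infimum over $y$ proves the lemma. ∎

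**Proof of Theorem 1(a), and of the same estimate for (NS) in $H^2$.** Define $N_j$ by $\exp(-20N_j^\theta)=2^{-j}$, and put
$$T_n=\sum_{j\ge n}4N_j^{-2}\le Cn^{1-2/\theta}.$$
This sum converges because $\theta<2$.

Let $f:H\to[0,1]$ be continuous, and put $\varphi_j=(\mathcal P_{T_j}f)^{[2^{-j}]}$. Lemma 9, with $R+2$ in place of $R$, gives for large $j$
$$\varphi_j\ge\mathcal P_{T_j-T_{j+1}}\varphi_{j+1}-N_j^{-A}\qquad\text{on the ball of radius }R+2.$$

Fix a large $n$, and start $u$ at $x$ with $\|x\|\le R$. For $j\ge n$, put $t_j=T_n-T_j$ and $E_j=\{\sup_{t\le t_j}\|Z_t\|\le1\}$. On $E_j$, (4) gives $\|u_{t_j}\|\le R+2$. By the Markov property,
$$\mathbb E[1_{E_j}\varphi_j(u_{t_j})]\ge\mathbb E[1_{E_{j+1}}\varphi_{j+1}(u_{t_{j+1}})]-N_j^{-A}.$$

The map $(t,y)\mapsto\mathcal P_tf(y)$ is jointly continuous, including at $t=0$. Hence $\varphi_j(u_{t_j})\to f(u_{T_n})$ almost surely. Summing over $j\ge n$, we find that for $\|y-x\|\le2^{-n}$,
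$$\mathcal P_{T_n}f(y)\ge\mathcal P_{T_n}f(x)-\mathbb P\Bigl(\sup_{t\le T_n}\|Z_t\|>1\Bigr)-\sum_{j\ge n}N_j^{-A}.$$

The error terms and the threshold for $n$ do not depend on $f$. By (3), and since $A$ is arbitrary,
$$\|\mathcal P_{T_n}(x,\cdot)-\mathcal P_{T_n}(y,\cdot)\|_{TV}\le C_{A'}n^{-A'}\qquad\text{for every }A'.$$
Markov operators contract total variation, so the same bound holds at all times $t\ge T_n$. Since $T_n\to0$, the result follows by taking $n=\lfloor\log_2(1/\|x-y\|)\rfloor$. ∎

## 7. Completion of the proofs

### Irreducibility of (RD)

The following saturation argument is known; see [AS, GHM, N]. We include it for completeness.

**Lemma 10.** *Under (A) or (B), $\mathcal P_T(x,U)>0$ for every $T>0$, every $x\in H$ and every nonempty open $U\subset H$.*

*Proof.* Consider $\dot u=\Delta u-P(u)+g(t)$, with piecewise constant controls $g(t)\in G$. Write $x\rightsquigarrow y$ if $x$ can be steered arbitrarily close to $y$ in arbitrarily short time. This relation is closed in $y$. It is transitive, by continuous dependence.

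Let $\mathcal E$ be the vector space of trigonometric polynomials $f$ such that $x\rightsquigarrow x+cf$ for all $x\in H$ and $c\in\mathbb R$. Applying the control $cf/t$ for a time $t\to0$ shows that $G\subset\mathcal E$.

Let $f\in\mathcal E$, and let $u$ be the uncontrolled solution started at $x+\lambda f$. Then $v=u-\lambda f$ solves
$$\dot v=\Delta v+\lambda\Delta f-P(v+\lambda f),\qquad v_0=x.$$
Let $c_P$ be the leading coefficient of $P$. For bounded $v$, the last two terms equal $-c_P\lambda^{m+1}f^{m+1}+O(\lambda^m)$. By the mild equation, $v$ stays bounded up to time $\lambda^{-m-1}$. Its value at that time tends to $x-c_Pf^{m+1}$ as $\lambda\to\infty$.

Adding $\lambda f$, running freely, and subtracting $\lambda f$ therefore shows that $x\rightsquigarrow x-c_Pf^{m+1}$. Since $m+1$ is odd, rescaling $f$ gives $f^{m+1}\in\mathcal E$.

By polarization, $\mathcal E$ is closed under products of $m+1$ elements. It thus contains all products of $am+1$ elements of $G$, for every $a$. By the proof of Lemma 7, these products span the trigonometric polynomials. Hence $x\rightsquigarrow y$ for all $x,y$.

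Choose a ball $U'$ and $t_1\in(0,T)$ such that uncontrolled solutions started in $U'$ remain in $U$ for time $t_1$. Run freely until time $T-t_1$, steer into $U'$ in time less than $t_1$, and run freely until time $T$.

The path $\int_0^te^{(t-t')\Delta}g(t')\,dt'$ for this control lies in the Cameron–Martin space of $Z$, and hence in the support of its law. The continuity statement in Lemma 4 finishes the proof. ∎

### Proof of Theorem 1(b) and (c)

We use Doeblin's argument, as in [H]. Condition (2) always holds for $\gamma=s+1$. By Lemma 4, there is a compact set $\mathcal C\subset H$ with $\mathcal P_1(x,\mathcal C)\ge1/2$ for all $x$. By part (a), there is an open ball $U$ about $0$ such that
$$\|\mathcal P_1(y,\cdot)-\mathcal P_1(y',\cdot)\|_{TV}\le1\qquad(y,y'\in U).$$

The function $x\mapsto\mathcal P_1(x,U)$ is lower semicontinuous, and it is positive by Lemma 10. It therefore has a positive minimum on $\mathcal C$. So $\mathcal P_2(x,U)\ge\delta>0$ for all $x$, and
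$$\|\mathcal P_3(x,\cdot)-\mathcal P_3(y,\cdot)\|_{TV}\le\delta+2(1-\delta)=2-\delta\qquad(x,y\in H).$$

Thus $\mathcal P_3^*$ contracts total variation distance by the factor $1-\delta/2$. Its unique fixed point $\mu_*$ is invariant under every $\mathcal P_t^*$, since these operators commute. Moreover,
$$\|\mathcal P_t^*\mu-\mu_*\|_{TV}\le2(1-\delta/2)^{\lfloor t/3\rfloor}.$$
For $V=1+\|\cdot\|_{H^\gamma}^p$ and $t\ge t_*$,
$$\int V\,d|\mathcal P_t^*\mu-\mu_*|\le\Bigl(\sup_x\mathcal P_{t_*}V(x)\Bigr)\|\mathcal P_{t-t_*}^*\mu-\mu_*\|_{TV}.$$
The supremum is finite by Lemma 4. This proves (c).

Finally, suppose that $\mathcal P_t(x,\Gamma)>0$ for a Borel set $\Gamma$. The continuous function $\mathcal P_{t/2}(\cdot,\Gamma)$ is then positive on a nonempty open set. By Lemma 10, $\mathcal P_t(y,\Gamma)>0$ for every $y$. So the measures $\mathcal P_t(y,\cdot)$ are equivalent to one another, and hence to $\mu_*=\int\mathcal P_t(y,\cdot)\,\mu_*(dy)$. ∎

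### Proof of Theorem 2

Every proper subgroup of $\mathbb Z^d$ is annihilated by a nontrivial character. So there is $\xi_0\in\mathbb T^d\setminus\{0\}$ such that $e^{ik\cdot\xi_0}$ takes a single value $\varsigma$ on $\mathcal K$. Since $\mathcal K$ is symmetric, $\varsigma=\pm1$. If $\mathcal K$ is empty, take $\varsigma=1$.

The isometry $\mathcal Su=\varsigma u(\cdot+\xi_0)$ is not the identity. It fixes the noise and commutes with the drift. Writing $u^x$ for the solution started at $x$, we get $\mathcal Su_t^x=u_t^{\mathcal Sx}$.

The difference $v=u^x-u^{\mathcal Sx}$ solves $\dot v=\Delta v+Vv$ with a potential $V$ that is bounded on finite time intervals. By the classical backward uniqueness theorem for such equations [BT], $v_t=0$ implies $v_0=0$.

Let $H_0$ be the proper closed subspace fixed by $\mathcal S$. Then $\mathcal P_t(0,H_0)=1$, whereas $\mathcal P_t(x,H_0)=0$ for every $x\notin H_0$. ∎

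### Proof of Theorem 3

We use three standard facts about (NS); see [KS, Ch. 2] and [EM].

1. For $t>0$, almost surely, $x\mapsto u_t^x$ is continuous in $L^2$ and maps bounded subsets of $L^2_0$ to bounded subsets of $H^3$. By interpolation, it is continuous from $L^2_0$ to $H^2$.
2. $\mathbb E\|u_t^x\|_{L^2}^2\le e^{-ct}\|x\|_{L^2}^2+C$.
3. For all $R,\varepsilon>0$ there is $T$ such that $\inf_{\|x\|_{L^2}\le R}\mathbb P(\|u_T^x\|_{L^2}<\varepsilon)>0$.

By fact 1, Section 6 and dominated convergence,
$$\|\mathcal P_{2t}(x,\cdot)-\mathcal P_{2t}(y,\cdot)\|_{TV}\le\mathbb E\|\mathcal P_t(u_t^x,\cdot)-\mathcal P_t(u_t^y,\cdot)\|_{TV}\longrightarrow0$$
as $y\to x$ in $L^2$. This is the first assertion.

Combining continuity at $0$ with fact 3, we find that for every $R$ there is $T$ with
$$\sup_{\|x\|_{L^2},\|y\|_{L^2}\le R}\|\mathcal P_T(x,\cdot)-\mathcal P_T(y,\cdot)\|_{TV}<2.$$
We now apply Harris' theorem in the form of [HMS, Theorem 1.5]. It states that if $\mathcal P_tV\le Ce^{-ct}V+C$ and every sublevel set of $V$ has the overlap property just displayed, then there is a unique invariant measure, and
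$$\|\mathcal P_t(x,\cdot)-\mu_*\|_{TV}\le C(1+V(x))e^{-\lambda_*t}.$$
By fact 2, it applies with $V=\|\cdot\|_{L^2}^2$. ∎

**Remark.** Theorem 1 does not cover noise that fails both the decay bound in (A) and the lower bound in (B), such as polynomially decaying noise on a sparse infinite set of modes.
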